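\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Grp}{\mathfrak{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cint}{\operatorname{int}C}
\newcommand{\set}[2]{\{#1\mid #2\}}

\begin{document}
\title[Classification of self-similar $p$-energies]{A Collatz-Wielandt classification of self-similar $p$-energies on finitely ramified fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Self-similar $p$-energies on a finitely ramified fractal come from the eigenvectors of a renormalization map acting on an infinite dimensional cone. We classify these eigenvectors for every $1<p<\infty$, every connected post-critically finite set, and every choice of weights for which one exists. They are parametrized by an open orthant of finite dimension, and they are automatically convex, differentiable and Markovian. In particular, the $p$-energy of the Sierpi\'nski gasket is unique up to a factor, even when no symmetry is imposed. This answers a question of Herman, Peirone and Strichartz. The main step is a Collatz-Wielandt type comparison between sub- and super-eigenvectors. We also prove that the normalized iterates of a convex form converge along an arithmetic progression, and we extend Sabot's uniqueness criterion to all $p$.
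\end{abstract}
\maketitle

\section{Introduction}
Energies obtained by renormalization take the place of $\int|\nabla f|^p$ on spaces that have no gradient. They are used to construct diffusions and Laplacians on fractals when $p=2$~\cite{Kus89,Lin90,FHK94,Kig01}, and Sobolev spaces and non-linear potential theory for other values of $p$~\cite{HPS04,CGQ22,Kig23,KS24,MS25}.

A basic problem is to decide whether such an energy is determined by its self-similarity. Let $K=\bigcup_{i\in S}F_i(K)$ be a connected post-critically finite (p.c.f.) self-similar set, with finite boundary $V_0$, and let $V_1=\bigcup_iF_i(V_0)$; the definitions are recalled in Section~\ref{sec-prelim}. Fix $1<p<\infty$ and weights $\rho_i>0$. By a \emph{form} we mean a continuous function $E:\R^{V_0}\to[0,\infty)$ that vanishes only at the constants and satisfies $E(tu+c)=|t|^pE(u)$ for $t,c\in\R$. The \emph{renormalization map} is
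\begin{equation}\label{e-T}
TE(u):=\inf\Big\{\sum_{i\in S}\rho_iE(v\circ F_i)\ \Big|\ v\in\R^{V_1},\ v|_{V_0}=u\Big\}\enspace,
\end{equation}
and an \emph{eigenform} is a form such that $TE=\lambda E$ for some $\lambda>0$. A self-similar energy on $K$ is determined by its trace on $V_0$, which is an eigenform (Proposition~\ref{p-continuum}).

Herman, Peirone and Strichartz~\cite{HPS04} proved that the Sierpi\'nski gasket has an eigenform for every $p$, and left its uniqueness open. Cao, Gu and Qiu~\cite{CGQ22} developed the existence theory for p.c.f.\ sets. They showed in particular that an affine nested fractal with symmetric weights has an eigenform for every $p$. Our main result describes all the eigenforms as soon as there is one.

\begin{theorem}[Classification of eigenforms]\label{th-main}
Let $K$ be a connected p.c.f.\ self-similar set, and suppose that $T$ has an eigenform, with eigenvalue $\lambda$. Then all eigenforms have this eigenvalue, and the following assertions hold.
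\begin{enumerate}
\item[(i)] There are an integer $1\leq d\leq\#V_0-1$ and vectors $u_1,\dots,u_d\in\R^{V_0}$ such that $E\mapsto(E(u_1),\dots,E(u_d))$ is a bijection from the set of eigenforms onto $(0,\infty)^d$. If $E,E'$ are forms with $TE\geq\lambda E$ and $TE'\leq\lambda E'$, then
\begin{equation}\label{e-cw}
\max_{u\text{ non-constant}}\frac{E(u)}{E'(u)}=\max_{1\leq j\leq d}\frac{E(u_j)}{E'(u_j)}\enspace.
\end{equation}
\item[(ii)] Every eigenform is a limit of traces of $p$-energies of finite networks. In particular, it is of class $C^1$, strictly convex modulo constants, and Markovian. It is quadratic if $p=2$.
\item[(iii)] There is an integer $\ell\geq1$, depending only on the maps $F_i$, such that $\lambda^{-n\ell}T^{n\ell}E$ converges to a form as $n\to\infty$, for every convex form $E$.
\end{enumerate}
\end{theorem}

Both $d$ and $\ell$ may exceed $1$ (Remark~\ref{r-vicsek}). We say that $K$ is \emph{simple} if every $q\in V_0$ is fixed by one of the maps $F_i$ and $V_0\setminus\{q\}$ lies in a single component of $K\setminus\{q\}$. Nested fractals are simple (Remark~\ref{r-nested}). Symmetry groups are defined in Section~\ref{sec-prelim}.

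\begin{theorem}[Uniqueness]\label{th-unique}
Suppose that $K$ is simple and that $T$ has an eigenform. Then $\ell=1$ and $d\leq\#V_0/2$. Moreover, up to a positive factor:
\begin{enumerate}
\item[(i)] if $\#V_0\leq3$, there is exactly one eigenform;
\item[(ii)] if a symmetry group acts transitively on $V_0$, there is exactly one invariant eigenform;
\item[(iii)] if a symmetry group acts primitively on $V_0$, there is exactly one eigenform.
\end{enumerate}
\end{theorem}

Assertion (i) settles the question of~\cite{HPS04}, and it applies to the gasket with unequal weights as well. Assertion (ii) covers the affine nested fractals. Assertion (iii) covers the Sierpi\'nski gaskets of every dimension and level, and the pentagasket. A further consequence is that the whole sequence of rescaled graph $p$-energies on these sets $\Gamma$-converges, without averaging or extraction of a subsequence (Proposition~\ref{p-continuum}). Proposition~\ref{p-sabot} gives a uniqueness criterion for general p.c.f.\ sets. We do not address existence, which fails for some weights~\cite{Sab97,CGQ22}.

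These theorems should be compared with the theory of quadratic Dirichlet forms. There the cone is finite dimensional and harmonic extension is linear. Metz~\cite{Met93,Met95} found non-uniqueness on the Vicsek set and introduced Hilbert's metric in this subject. Sabot~\cite{Sab97} proved a general uniqueness criterion and the uniqueness of the symmetric eigenform on nested fractals. Peirone~\cite{Pei00,Pei14} proved the convergence of the iterates and characterized uniqueness by means of Perron vectors attached to the vertices. We borrow from Sabot and Peirone the use of these vectors, and the observation that harmonic extension preserves the set where the ratio of two eigenforms is extremal. Theorem~\ref{th-main} says more even for $p=2$, since it excludes non-quadratic eigenforms.

For general $p$, the closest uniqueness result that we know is due to Yang~\cite{Yan26}. It concerns the Sierpi\'nski carpet, which is not p.c.f., and relies on the symmetries of the square. We also understand that Kajino and Shimizu have announced, for highly symmetric p.c.f.\ sets, a strong comparison principle and an analysis of harmonic functions near a vertex. We have not seen that work. In the symmetric setting, it may overlap with Sections~\ref{sec-strong} and~\ref{sec-vertex} and with Theorem~\ref{th-unique}(ii).

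We use two tools from the Collatz-Wielandt theory of Akian, Gaubert and Nussbaum~\cite{AGN11}. They control an order-preserving homogeneous map of a normal cone through its sub- and super-eigenvectors, and they produce eigenvectors by adding a small interior vector, which makes the map contracting. Forms are precisely the interior points of a normal cone. The perturbation argument gives us eigenforms with prescribed properties, and the Collatz-Wielandt theorem gives the Perron vectors at the vertices. Sub- and super-eigenvectors are also compared in~\eqref{e-cw}, in which finitely many extreme functionals of the dual cone suffice. Both uniqueness and convergence are deduced from this formula.

Section~\ref{sec-prelim} collects background material. In Section~\ref{sec-ref} we select an eigenform with good regularity, and we study its harmonic functions in Sections~\ref{sec-strong} and~\ref{sec-vertex}. Theorem~\ref{th-main} is proved in Sections~\ref{sec-class} and~\ref{sec-conv}. The applications, including Theorem~\ref{th-unique}, are in Section~\ref{sec-unique}.

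\section{Preliminary results about p.c.f.\ sets and cones of forms}\label{sec-prelim}
Let $S$ be a finite set, let $K$ be a compact connected metric space, and let $F_i:K\to K$, $i\in S$, be continuous and injective. We assume that there is a continuous surjection $\pi:S^\N\to K$ with $\pi(i\omega)=F_i(\pi(\omega))$. The elements of $\pi^{-1}(x)$ are the \emph{addresses} of $x$. With $\sigma$ denoting the shift, $K$ is \emph{p.c.f.}\ if
\[
P:=\bigcup_{n\geq1}\sigma^n\pi^{-1}\Big(\bigcup_{i\neq j}F_i(K)\cap F_j(K)\Big)
\]
is finite. We put $V_0:=\pi(P)$ and assume that $\#V_0\geq2$. For a word $w=i_1\cdots i_n$, we write $F_w=F_{i_1}\circ\dots\circ F_{i_n}$ and $\rho_w=\rho_{i_1}\cdots\rho_{i_n}$. The set $K_w=F_w(K)$ is an \emph{$n$-cell}, and $F_w(V_0)$ is its set of vertices. Let $V_n=\bigcup_{w\in S^n}F_w(V_0)$ and $V_*=\bigcup_nV_n$. We use the following standard facts~\cite[\S1.3 and \S1.6]{Kig01}.
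\begin{enumerate}
\item[(K1)] The sets $V_n$ increase, $V_*$ is dense, and the largest diameter of an $n$-cell tends to $0$.
\item[(K2)] Distinct $n$-cells meet only at common vertices. Hence $F_w(K\setminus V_0)$ is open in $K$ and disjoint from $V_n$, for $w\in S^n$.
\item[(K3)] $K$ is locally connected, and so its connected open subsets are arcwise connected.
\item[(K4)] $\pi^{-1}(V_0)=P$. For each $m\geq1$, the maps $F_w$, $w\in S^m$, make $K$ a p.c.f.\ set with the same $V_0$.
\end{enumerate}

A \emph{piece} is a component $O$ of $K\setminus V_0$. It is open, and $\emptyset\neq\partial O\subset V_0$. We write $x\sim y$ if $x,y\in V_0$ lie on the boundary of a common piece. The graph $(V_0,\sim)$ is connected. Indeed, by (K3), each of its components, together with the adjacent pieces, is an open subset of $K$, and these subsets partition $K$.

A point $q\in V_0$ is \emph{periodic} if $F_w(q)=q$ for some non-empty word $w$. We denote by $\mathcal U_q$ the finite set of components of $K\setminus\{q\}$ that meet $V_0$.

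\begin{lemma}\label{l-periodic}
Let $q\in V_0$ and $F_w(q)=q$, with $w$ non-empty. Then $www\cdots$ is the only address of $q$, and there is a permutation $\tau$ of $\mathcal U_q$ such that $F_w(U)\subset\tau(U)$ for all $U\in\mathcal U_q$.
\end{lemma}
\begin{proof}
If $\omega$ is an address of $q$, so is $w^k\omega$ for every $k$. Since $P$ is finite, two of these coincide, and so $\omega=www\cdots$. It follows that $K_w$ is a neighborhood of $q$.

Every component $U$ of $K\setminus\{q\}$ is open and has closure $U\cup\{q\}$. Let $\tau(U)$ be the component containing $F_w(U)$. Every component meets $K_w\setminus\{q\}$, so $\tau$ is onto. If $U\cap V_0=\emptyset$, then, by (K2), $F_w(U)$ is open and disjoint from $V_0$. It is also closed in $K\setminus\{q\}$, so $\tau(U)=F_w(U)\notin\mathcal U_q$. Therefore $\tau(\mathcal U_q)\supset\mathcal U_q$, and $\tau$ permutes this finite set.
\end{proof}

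We define $\ell$ as the least positive integer such that, for every periodic $q$, the word $w(q)$ made of the first $\ell$ letters of its address satisfies
\begin{equation}\label{e-ell}
F_{w(q)}(q)=q\quad\text{and}\quad F_{w(q)}(U)\subset U\quad\text{for all }U\in\mathcal U_q\enspace.
\end{equation}
If $K$ is simple, then $\ell=1$.

Let $X$ be the quotient of $\R^{V_0}$ by the constants; we do not distinguish a vector from its class. Let $C$ be the cone of continuous functions $E:X\to[0,\infty)$ such that $E(tu)=|t|^pE(u)$, with the topology of uniform convergence on bounded sets. The set of forms is $\Cint$. For two forms, we write $M(E/E')=\max_{u\neq0}E(u)/E'(u)$. Thompson's metric $d_T(E,E')=\log\max(M(E/E'),M(E'/E))$ defines the topology of $\Cint$. A closed set of convex forms lying between two given forms is compact, since its elements are locally equi-Lipschitz.

For $v\in\R^{V_n}$, put $\Lambda_nE(v)=\sum_{w\in S^n}\rho_wE(v\circ F_w)$. By (K2), one can minimize separately in each cell, so
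\begin{equation}\label{e-trace}
\Lambda_m(T^{n-m}E)(f)=\inf\set{\Lambda_nE(v)}{v|_{V_m}=f}\qquad(0\leq m\leq n,\ f\in\R^{V_m})\enspace.
\end{equation}
If $E$ is a form, $\Lambda_nE$ vanishes only at the constants, because $K$ is connected. The infimum is then attained, and $TE$ is a form. The map $T:\Cint\to\Cint$ is order-preserving and homogeneous, hence nonexpansive for $d_T$. It sends convex forms to convex forms.

A \emph{network form} is a form
\[
E(u)=\min\Big\{\sum_{x,y\in W}c_{xy}|v(x)-v(y)|^p\ \Big|\ v\in\R^W,\ v|_{V_0}=u\Big\}\enspace,
\]
where $W\supset V_0$ is finite and the conductances $c_{xy}\geq0$ define a connected graph. Let $\Net$ be the closure in $\Cint$ of the set of network forms; such a class is used in~\cite{CGQ22}. Gluing two networks along $V_0$ shows that $\Net$ is convex. Placing a copy of a network in each cell, and using the continuity of $T$, shows that $T\Net\subset\Net$. More generally, if $E\in\Net$ and $\gamma_w>0$, the trace on $V_0$ of $v\mapsto\sum_{w\in S^n}\gamma_wE(v\circ F_w)$ belongs to $\Net$.

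We write $p'=p/(p-1)$, and $\partial_xE$ for the derivative of $E$ with respect to $u(x)$. The next lemma is known; the use of Clarkson's inequalities to obtain differentiability follows~\cite{KS24}.

\begin{lemma}\label{l-net}
Let $E\in\Net$. Then $E^{1/p}$ is a norm on $X$, and $E$ is strictly convex and $C^1$ on $X$. It is Markovian, meaning that $E(\varphi\circ u)\leq E(u)$ for every $1$-Lipschitz $\varphi:\R\to\R$, and it is quadratic if $p=2$. Moreover, for $u,v\in\R^{V_0}$ and $x\in V_0$,
\begin{gather}
E(u\vee v)+E(u\wedge v)\leq E(u)+E(v)\enspace,\label{e-submod}\\
u\leq v\ \text{ and }\ u(x)=v(x)\implies\partial_xE(v)\leq\partial_xE(u)\enspace.\label{e-flux}
\end{gather}
\end{lemma}
\begin{proof}
Write $\|\cdot\|=E^{1/p}$, $s=\min(p,p')$ and $s'=\max(p,p')$. The energy $\sum c_{xy}|v(x)-v(y)|^p$ satisfies the Markov property and~\eqref{e-submod}. Its $p$th root satisfies the triangle inequality and Clarkson's inequality~\cite{Cla36}
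\begin{equation}\label{e-clarkson}
\|u+v\|^{s'}+\|u-v\|^{s'}\leq2(\|u\|^s+\|v\|^s)^{s'/s}\enspace.
\end{equation}
Applying these inequalities to minimizing extensions of $u$ and $v$ gives them for network forms, and hence for $E$. When $p=2$, being quadratic is also preserved by traces and limits.

Taking $\|u\|=\|v\|=1$ in~\eqref{e-clarkson} shows that the norm is strictly convex. For $u\neq0$, \eqref{e-clarkson} also gives $\|u+tv\|+\|u-tv\|\leq2\|u\|+o(t)$. So the convex function $E$ is differentiable, and therefore $C^1$. To get~\eqref{e-flux}, apply~\eqref{e-submod} to $u+t\one_x$ and $v$, and let $t\downarrow0$.
\end{proof}

Finally, suppose that the $F_i$ are similitudes of a Euclidean space. A \emph{symmetry group} is a finite group $\Grp$ of isometries preserving $V_0$ such that, for each $g\in\Grp$, there are a permutation $i\mapsto g\cdot i$ of $S$ and elements $g_i\in\Grp$ with
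\begin{equation}\label{e-sym}
g\circ F_i=F_{g\cdot i}\circ g_i\enspace,\qquad\rho_{g\cdot i}=\rho_i\enspace.
\end{equation}
Such a $g$ preserves every $V_n$, and hence $K$. A form is \emph{invariant} if $E(u\circ g)=E(u)$ for all $g\in\Grp$. In that case $\Lambda_1E(v\circ g)=\Lambda_1E(v)$, so $TE$ is invariant. The action on $V_0$ is \emph{primitive} if it is transitive and preserves no non-trivial partition.

\section{Existence of a regular eigenform}\label{sec-ref}
In the rest of the paper, $T$ has an eigenform $E_*$. Dividing the weights by its eigenvalue, we assume that $TE_*=E_*$. Any form $E$ satisfies $aE_*\leq E\leq bE_*$ for some $a,b>0$, and all the $T^nE$ satisfy the same bounds. Thus every eigenform has eigenvalue $1$.

The following lemma is a special case of Schauder's theorem. We prove it by the perturbation argument of~\cite[\S7]{AGN11}.

\begin{lemma}\label{l-fix}
A non-empty compact convex set $\mathcal D\subset\Cint$ such that $T\mathcal D\subset\mathcal D$ contains an eigenform.
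\end{lemma}
\begin{proof}
Fix $E_0\in\mathcal D$, and $\delta>0$ such that $E_0\geq\delta E$ for all $E\in\mathcal D$. For $0<\epsilon<1$, the map $T_\epsilon E=(1-\epsilon)TE+\epsilon E_0$ preserves $\mathcal D$. If $E,E'\in\mathcal D$ and $E\leq(1+t)E'$ with $t\geq0$, then
\[
T_\epsilon E\leq(1+t)T_\epsilon E'-t\epsilon E_0\leq\big(1+(1-\epsilon\delta)t\big)T_\epsilon E'\enspace.
\]
So $T_\epsilon$ strictly decreases non-zero distances, and a minimizer of $d_T(E,T_\epsilon E)$ over $\mathcal D$ is fixed by $T_\epsilon$. Any cluster point of these fixed points as $\epsilon\to0$ is fixed by $T$.
\end{proof}

We call a form \emph{local} if it is a finite sum of real functions on $\R^{V_0}$, each of which depends only on $u|_{\partial O}$ for some piece $O$.

\begin{lemma}\label{l-local}
The set of local forms is convex, closed in $\Cint$, and preserved by $T$. If $E$ is local and strictly convex on $X$, the minimizer of $\Lambda_nE$ with boundary values $u$ is unique, and its restriction to a piece $O$ depends only on $u|_{\partial O}$.
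\end{lemma}
\begin{proof}
For $I\subset V_0$, the function $E_I(u)=\sum_{I'\subset I}(-1)^{\#(I\setminus I')}E(u\one_{I'})$ depends only on $u|_I$, and $E=\sum_IE_I$. Hence $E$ is local if and only if $E_I=0$ whenever $I$ is contained in no $\partial O$. This condition is linear and closed.

Let $O'$ be a piece and $w\in S^n$. By (K2), $F_w(O')$ lies in a piece $O$, so $F_w(\partial O')\subset O\cup\partial O$. If $E$ is local, $\Lambda_nE(v)$ is therefore a sum, over pieces $O$, of functions of the restriction of $v$ to $O\cup\partial O$. The pieces partition $V_n\setminus V_0$, so the minimization splits into independent problems, one for each piece. If $E$ is strictly convex on $X$, then $\Lambda_nE$ is strictly convex modulo constants, and the minimizer is unique. The lemma follows.
\end{proof}

\begin{proposition}\label{p-ref}
There is a local eigenform $G\in\Net$. If a symmetry group is given, $G$ can be chosen invariant.
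\end{proposition}
\begin{proof}
The network form $E_0(u)=\sum_{x\sim y}|u(x)-u(y)|^p$ is local and invariant. Choose $a,b>0$ with $aE_*\leq E_0\leq bE_*$, and apply Lemma~\ref{l-fix} to the set of local (invariant) elements of $\Net$ lying between $aE_*$ and $bE_*$.
\end{proof}

We fix such a $G$. For $u\in\R^{V_0}$, the minimizers of $\Lambda_nG$ with boundary values $u$ are consistent by~\eqref{e-trace}. They define the \emph{harmonic extension} $Hu:V_*\to\R$. Its values depend continuously on $u$, and $H(tu+c)=tHu+c$ for $t,c\in\R$. We put
\[
A_wu:=(Hu)\circ F_w|_{V_0}\enspace.
\]
These non-linear maps act on $X$, and $A_{ww'}=A_{w'}\circ A_w$. Let $G(u;v)=\frac1p\sum_x\partial_xG(u)v(x)$. Since $G^{1/p}$ is a norm on $X$,
\begin{equation}\label{e-holder}
G(u;u)=G(u)\enspace,\qquad G(u;\one)=0\enspace,\qquad|G(u;v)|\leq G(u)^{1/p'}G(v)^{1/p}\enspace.
\end{equation}
For all $n$ and all $v\in\R^{V_n}$, we have
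\begin{align}
G(u)&=\sum_{w\in S^n}\rho_wG(A_wu)\enspace,\label{e-mass}\\
G(u;v|_{V_0})&=\sum_{w\in S^n}\rho_wG(A_wu;v\circ F_w)\enspace.\label{e-green}
\end{align}
The second identity holds because $t\mapsto\Lambda_nG(Hu+tv)-G(u+tv|_{V_0})$ is nonnegative and vanishes at $0$.

\section{A strong comparison property}\label{sec-strong}
We have no strict version of~\eqref{e-flux} for a general element of $\Net$. Self-similarity allows us to use strict convexity instead.

\begin{proposition}\label{p-strong}
If $u\leq v$ in $\R^{V_0}$, then $Hu\leq Hv$. For each piece $O$, either $Hu=Hv$ on $O\cap V_*$, or $Hu<Hv$ at every point of $O\cap V_*$.
\end{proposition}
\begin{proof}
The functions $Hu\wedge Hv$ and $Hu\vee Hv$ extend $u$ and $v$. By~\eqref{e-submod}, the sum of their energies $\Lambda_nG$ is at most $G(u)+G(v)$. So both are minimizers, and $Hu\leq Hv$.

Let $K_w$ be an $n$-cell disjoint from $V_0$. Put $a=A_wu$, $b=A_wv$, and $I=\set{z\in V_0}{a(z)=b(z)}$. We claim that $I$ is empty or equal to $V_0$. For $z\in I$, the point $x=F_w(z)$ is not in $V_0$. Testing~\eqref{e-green} with $\one_x$ gives
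\[
\sum\rho_{w'}\big(\partial_{z'}G(A_{w'}u)-\partial_{z'}G(A_{w'}v)\big)=0\enspace,
\]
where the sum is over the pairs $(w',z')\in S^n\times V_0$ with $F_{w'}(z')=x$. All the terms are nonnegative by~\eqref{e-flux}. Hence $\partial_zG(a)=\partial_zG(b)$.

Choose $t>0$ such that $c:=a+t\one_{V_0\setminus I}\leq b$. By~\eqref{e-flux} again, $\partial_zG(c)=\partial_zG(a)$ for $z\in I$. Since the partial derivatives of $G$ sum to zero, we get $G(c;c-a)=G(a;c-a)$. By strict convexity, $c-a$ is constant, which proves the claim.

Now join two points $x,y\in O\cap V_*$ by an arc in $O$. For large $n$, we have $x,y\in V_n$, and the $n$-cells meeting the arc are disjoint from $V_0$. Among them is a chain leading from a cell with vertex $x$ to a cell with vertex $y$, in which consecutive cells share a vertex. By the claim, $Hu(x)=Hv(x)$ implies $Hu(y)=Hv(y)$.
\end{proof}

\section{Perron vectors at the periodic vertices}\label{sec-vertex}
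We shall use the finite dimensional Collatz-Wielandt theorem (\cite[Th.~3.1]{Nus86}; see also~\cite[Th.~1.1]{AGN11}) in the following form. A continuous, homogeneous and order-preserving self-map $B$ of $\R_+^m$ has an eigenvector in $\R_+^m\setminus\{0\}$ with eigenvalue $\sup_{x\geq0}\limsup_n\|B^nx\|^{1/n}$.

For a periodic vertex $q$, define
\[
B_q:=\rho_{w(q)}^{1/(p-1)}A_{w(q)}\enspace.
\]
When dealing with $B_q$, we identify $X$ with $\set{u\in\R^{V_0}}{u(q)=0}$. The sets $V_U:=U\cap V_0$, for $U\in\mathcal U_q$, partition $V_0\setminus\{q\}$.

\begin{proposition}\label{p-vertex}
Let $q$ be periodic. For each $U\in\mathcal U_q$, the map $B_q$ has a fixed point $h_U$ that is positive on $V_U$ and zero elsewhere. The iterates $B_q^n$ converge, uniformly on compact sets, to a map
\[
\Pi_qu=\sum_{U\in\mathcal U_q}a_U(u)h_U\enspace,\qquad a_U(u)\in\R\enspace,
\]
and $\partial_qG(\Pi_qu)=\partial_qG(u)$.
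\end{proposition}
\begin{proof}
Write $F=F_{w(q)}$ and $B=B_q$. A piece that meets $U$ is contained in $U$, and its boundary lies in $V_U\cup\{q\}$. By Lemma~\ref{l-local}, when $u(q)=0$,
\begin{equation}\label{e-depend}
(Hu)|_{U\cap V_*}\ \text{ depends only on }\ u|_{V_U}\enspace.
\end{equation}
By~\eqref{e-ell}, $B$ is thus the direct sum of maps $B_U:\R^{V_U}\to\R^{V_U}$. These are continuous and order-preserving, and they commute with multiplication by real numbers. Choose $k$ such that $F^k(K)\cap V_0=\{q\}$. Then $F^k(U)$ lies in one piece, and Proposition~\ref{p-strong} gives
\begin{equation}\label{e-dichotomy}
u\leq v\implies B_U^ku=B_U^kv\ \text{ or }\ B_U^ku<B_U^kv\text{ in every coordinate}\enspace.
\end{equation}

Let $\psi=-\partial_qG$. It is continuous, positively homogeneous of degree $p-1$, and order-preserving by~\eqref{e-flux}. Only one $\ell$-cell contains $q$, so~\eqref{e-green}, tested with $\one_q$, gives $\psi\circ B=\psi$. Since $G$ is local, $G(u)=\sum_UG(u\one_{V_U})$ when $u(q)=0$. Hence $\partial_xG(\one_{V_U})=0$ for $x\notin V_U\cup\{q\}$, and~\eqref{e-holder} yields
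\[
\psi(\one_{V_U})=pG(\one_{V_U})>0\enspace.
\]

In particular, $B^n\one_{V_U}$ stays away from $0$. The Collatz-Wielandt theorem provides a non-zero $h\in\R_+^{V_U}$ and $r\geq1$ with $B_Uh=rh$. Applying~\eqref{e-dichotomy} to $0\leq h$, we see that $h$ is positive on $V_U$. So $\psi(h)>0$, and $\psi(h)=r^{p-1}\psi(h)$ forces $r=1$. We take $h_U=h$.

For $u\in\R^{V_U}$, let $M(u)$ and $m(u)$ be the maximum and the minimum of $u/h$. Every real multiple of $h$ is fixed, so $M(B_U^nu)$ is nonincreasing and $m(B_U^nu)$ is nondecreasing. Let $a=\lim_nM(B_U^nu)$, and let $z$ be a cluster point of the bounded sequence $B_U^nu$. Then $z\leq ah$ and $M(B_U^kz)=a$. By~\eqref{e-dichotomy}, $B_U^kz=ah$. Thus $ah$ is a cluster point too, and $m(B_U^nu)\to a$. This shows that $B_U^nu\to ah$. Dini's theorem, applied to $(M-m)\circ B_U^n$, gives uniform convergence on compact sets. The last assertion follows from $\psi\circ B=\psi$.
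\end{proof}

\begin{lemma}\label{l-nonzero}
For every $u\in X\setminus\{0\}$, there are a word $w$ and a periodic vertex $q$ such that $\Pi_qA_wu\neq0$.
\end{lemma}
\begin{proof}
Choose $x\in V_0$ with $\partial_xG(u)\neq0$. Since $P$ is finite and $\sigma P\subset P$, there is an $n$ such that $\sigma^nP$ consists of periodic sequences. By~\eqref{e-green}, tested with $\one_x$, there are $w\in S^n$ and $q\in V_0$ with $F_w(q)=x$ and $\partial_qG(A_wu)\neq0$. If $\omega$ is an address of $q$, then $w\omega\in P$, so $\omega$ is periodic. Hence $q$ is periodic, and $\partial_qG(\Pi_qA_wu)\neq0$.
\end{proof}

\begin{corollary}\label{c-rankone}
There is a finite set $\Delta\subset X\setminus\{0\}$ with the following property. For every $u\in X\setminus\{0\}$, there are $e\in\Delta$, words $w_n$, numbers $t_n>0$, and a function $\alpha:X\to\R$ such that $\alpha(u)\neq0$ and
\[
t_nA_{w_n}v\to\alpha(v)e\qquad\text{for all }v\in X\enspace.
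\]
\end{corollary}
\begin{proof}
Let $q$ be periodic and $U\in\mathcal U_q$. Since $G(h_U;h_U)>0$, some $x\in V_U$ satisfies $\partial_xG(h_U)\neq0$. By~\eqref{e-green}, for every $n$ there is an $n$-cell $K_w\ni x$ with $A_wh_U\neq0$ in $X$. As $U$ is open, we can therefore choose a word $w_U$ such that $K_{w_U}\subset U$ and $e_U:=A_{w_U}h_U\neq0$. By~\eqref{e-depend}, $A_{w_U}\Pi_qv=a_U(v)e_U$ for all $v$. Let $\Delta$ be the set of all these vectors $e_U$.

Given $u$, take $w$ and $q$ as in Lemma~\ref{l-nonzero}, and $U$ such that $a_U(A_wu)\neq0$. The maps $A_{w_U}B_q^nA_w$ are of the form $t_nA_{w_n}$, and they converge to $v\mapsto a_U(A_wv)e_U$.
\end{proof}

\section{Eigenforms and Collatz-Wielandt ratios}\label{sec-class}
We say that $Z\subset X$ is \emph{stable} if it is closed, contains a non-zero vector, and satisfies $\R Z\subset Z$ and $A_iZ\subset Z$ for all $i\in S$. By Corollary~\ref{c-rankone}, a stable set contains some $e\in\Delta$, and hence the smallest stable set containing $e$. Consequently, there are finitely many minimal stable sets $Z_1,\dots,Z_d$, and every stable set contains one of them. By minimality, $Z_j\cap Z_k=\{0\}$ for $j\neq k$. We choose $u_j\in Z_j$ with $G(u_j)=1$.

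The next result contains assertions (i) and (ii) of Theorem~\ref{th-main}.

\begin{theorem}\label{th-class}
If $E,E'$ are forms such that $E\leq TE$ and $TE'\leq E'$, then
\begin{equation}\label{e-compare}
M(E/E')=\max_{1\leq j\leq d}E(u_j)/E'(u_j)\enspace.
\end{equation}
For every $c\in(0,\infty)^d$, there is exactly one eigenform $E_c$ such that $E_c(u_j)=c_j$ for all $j$. It belongs to $\Net$, and it equals $c_jG$ on $Z_j$. Finally, $d\leq\#V_0-1$.
\end{theorem}

The construction of $E_c$ requires a lemma. By~\eqref{e-mass}, each $u\in X$ defines a measure $\mu_u$ on $S^\N$, its \emph{energy measure}, which gives mass $\mu_u[w]=\rho_wG(A_wu)$ to the cylinder of sequences beginning with $w$. The proof below is a Hellinger integral argument, as in Kakutani's theorem on product measures. For quadratic energy measures, see~\cite{Kus89,Hin05} for singularity results of a similar kind.

\begin{lemma}\label{l-singular}
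If $u\in Z_j$ and $v\in Z_k$ with $j\neq k$, then $\mu_u$ and $\mu_v$ are mutually singular, and $G(u;v)=0$.
\end{lemma}
\begin{proof}
Put $\theta_n(u,v)=\sum_{w\in S^n}\mu_u[w]^{1/p'}\mu_v[w]^{1/p}$. This is continuous in $(u,v)$, and nonincreasing in $n$ by H\"older's inequality. Let $L$ be the compact set of pairs in $Z_j\times Z_k$ with $G(u)=G(v)=1$.

Suppose that $\theta_n(u,v)=1$ for all $n$, at some point of $L$. The equality case of H\"older's inequality gives $G(A_wu)=G(A_wv)$ for all $w$. In Corollary~\ref{c-rankone}, we then have $|\alpha(v)|=|\alpha(u)|\neq0$. Hence $e\in Z_j\cap Z_k$, which is impossible.

By compactness, there are $m$ and $\kappa<1$ such that $\theta_m\leq\kappa$ on $L$. By homogeneity, $\theta_m\leq\kappa\theta_0$ on $Z_j\times Z_k$. Since $Z_j$ and $Z_k$ are stable,
\[
\theta_{n+m}(u,v)=\sum_{w\in S^n}\rho_w\theta_m(A_wu,A_wv)\leq\kappa\theta_n(u,v)\enspace,
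\]
and so $\theta_n(u,v)\to0$. The total mass of $\mu_u\wedge\mu_v$ is at most $\sum_{w\in S^n}\min(\mu_u[w],\mu_v[w])\leq\theta_n(u,v)$. Also, $|G(u;v)|\leq\theta_n(u,v)$, by~\eqref{e-holder} and by~\eqref{e-green} tested with $Hv$. Both quantities therefore vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-class}]
We first prove~\eqref{e-compare}. Since $E$ and $E'$ have no regularity, we maximize two ratios in succession, in order to return to $G$. Define
\begin{align*}
\alpha&=M(E/E')\enspace,& Y&=\set{u\in X}{E(u)=\alpha E'(u)}\enspace,\\
\beta&=\max_{u\in Y\setminus\{0\}}G(u)/E'(u)\enspace,& Z&=\set{u\in Y}{G(u)=\beta E'(u)}\enspace.
\end{align*}
Let $u\in Z$, and let $v\in\R^{V_1}$ be an extension of $u$ with $\Lambda_1E'(v)=TE'(u)$. Then
\[
E(u)\leq TE(u)\leq\Lambda_1E(v)\leq\alpha\Lambda_1E'(v)\leq\alpha E'(u)=E(u)\enspace.
\]
Equality holds throughout, so $v\circ F_i\in Y$ for all $i$. It follows that
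\[
G(u)\leq\Lambda_1G(v)\leq\beta\Lambda_1E'(v)\leq\beta E'(u)=G(u)\enspace.
\]
Equality in the first step gives $v=Hu$ on $V_1$. Equality in the second gives $A_iu=v\circ F_i\in Z$ for all $i$. Thus $Z$ is stable, and it contains some $u_j$. This proves~\eqref{e-compare}, which implies the uniqueness of $E_c$.

We next construct $E_c$. Let $a=\min_jc_j$ and $b=\max_jc_j$. Let $\mathcal D$ be the set of $E\in\Net$ such that $aG\leq E\leq bG$ and, for all $j$, all $u\in Z_j$ and all $x\in X$,
\begin{equation}\label{e-D}
E(u)\leq c_jG(u)\enspace,\qquad c_j^{1/p}|G(u;x)|\leq G(u)^{1/p'}E(x)^{1/p}\enspace.
\end{equation}
These conditions are pointwise bounds on $E$, so $\mathcal D$ is convex and compact. Taking $x=u$ shows that its elements equal $c_jG$ on $Z_j$. In view of Lemma~\ref{l-fix}, it suffices to show that $\mathcal D$ is preserved by $T$ and non-empty.

Let $E\in\mathcal D$ and $u\in Z_j$. Since $A_iu\in Z_j$, we have $TE(u)\leq\sum_i\rho_iE(A_iu)\leq c_jG(u)$. If $v\in\R^{V_1}$ extends $x$, then~\eqref{e-green}, \eqref{e-D} and H\"older's inequality give
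\[
c_j^{1/p}|G(u;x)|\leq\sum_i\rho_iG(A_iu)^{1/p'}E(v\circ F_i)^{1/p}\leq G(u)^{1/p'}\big(\Lambda_1E(v)\big)^{1/p}\enspace.
\]
Minimizing over $v$, we conclude that $TE\in\mathcal D$.

Let $D_j$ be a countable dense subset of $\set{u\in Z_j}{G(u)=1}$. Let $\nu_j$ be a convex combination, with positive coefficients, of all the measures $\mu_u$ with $u\in D_j$. By Lemma~\ref{l-singular}, the $\nu_j$ are mutually singular. So there is a Borel function $\gamma:S^\N\to[a,b]$ that equals $c_j$ almost everywhere for $\nu_j$, for each $j$. By martingale convergence, there are functions $\gamma_n:S^\N\to[a,b]$, depending only on the first $n$ letters, that converge to $\gamma$ almost everywhere for $\sum_j\nu_j$. Define
\[
G_n(x)=\min\Big\{\sum_{w\in S^n}\gamma_n(w)\rho_wG(v\circ F_w)\ \Big|\ v\in\R^{V_n},\ v|_{V_0}=x\Big\}\enspace.
\]
Then $G_n\in\Net$ and $aG\leq G_n\leq bG$, so a subsequence converges to some $E\in\Net$. For $u\in D_j$, we have
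\[
G_n(u)\leq\int\gamma_n\,d\mu_u\enspace,\qquad
|G(u;x)|\leq\Big(\int\gamma_n^{-p'/p}\,d\mu_u\Big)^{1/p'}G_n(x)^{1/p}\enspace.
\]
The first inequality is obtained by taking $v=Hu$. The second follows from~\eqref{e-green}, \eqref{e-holder} and H\"older's inequality. The two integrals tend to $c_j$ and $c_j^{-p'/p}$. Hence $E$ satisfies~\eqref{e-D} for $u\in D_j$, and then for all $u\in Z_j$ by continuity and homogeneity. Thus $E\in\mathcal D$.

Finally, Lemma~\ref{l-singular} shows that $(G(u_j;u_k))_{j,k}$ is the identity matrix. Since $G(u_j;\cdot)$ is linear on $X$, the vectors $u_k$ are independent in $X$, and $d\leq\#V_0-1$.
\end{proof}

\begin{remark}
By~\eqref{e-compare}, the map $c\mapsto E_c$ is a homogeneous order isomorphism. It is also an isometry for Thompson's metric and for Hilbert's projective metric.
\end{remark}

\section{Convergence of the renormalization iterates}\label{sec-conv}
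We now prove Theorem~\ref{th-main}(iii), by applying~\eqref{e-compare} to the upper and lower envelopes of an $\omega$-limit set.

\begin{theorem}\label{th-conv}
For every convex form $E$, the sequence $T^{n\ell}E$ converges in $\Cint$ to a fixed point of $T^\ell$.
\end{theorem}
\begin{proof}
By (K4), we may replace $S$ by $S^\ell$, and so assume that $\ell=1$. The forms $T^nE$ are convex and lie between two multiples of $G$. Their set $\Omega$ of cluster points is therefore a non-empty compact subset of $\Cint$, and $T\Omega=\Omega$.

Fix $j$. For any form $Q$, we have
\begin{equation}\label{e-test}
TQ(u)\leq\sum_i\rho_iQ(A_iu)\enspace.
\end{equation}
Together with~\eqref{e-mass}, this shows that the maximum of $T^nE/G$ on $Z_j\setminus\{0\}$ is nonincreasing in $n$. Let $c_j$ be its limit. For each $Q\in\Omega$, the maximum of $Q/G$ on $Z_j\setminus\{0\}$ equals $c_j$.

We claim that $Q=c_jG$ on all of $Z_j$. Put
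\[
Y_n=\set{u\in Z_j}{T^nQ(u)=c_jG(u)}\qquad(n\geq0)\enspace.
\]
These sets are closed and invariant under scalar multiplication. Since $T^nQ\in\Omega$, there are $y_n\in Y_n$ with $G(y_n)=1$. By~\eqref{e-test} and~\eqref{e-mass}, $A_iY_{n+1}\subset Y_n$ for all $i$. Let $y$ be the limit of a subsequence of $(y_k)$. Lemma~\ref{l-nonzero} gives a word $w$, of length $m$ say, and a periodic vertex $q$ such that $h:=\Pi_qA_wy\neq0$. Since $\ell=1$, the map $B_q$ is a multiple of some $A_i$. Hence
\[
B_q^{\,k-m-n}A_wy_k\in Y_n\qquad\text{for }k\geq m+n\enspace.
\]
For fixed $n$, these vectors tend to $h$ along the subsequence, by the uniform convergence in Proposition~\ref{p-vertex}. So $h\in\bigcap_nY_n$, and this intersection is a stable subset of $Z_j$. By minimality it equals $Z_j$. In particular $Y_0=Z_j$, as claimed.

Let $\overline E(u)=\max_{Q\in\Omega}Q(u)$ and $\underline E(u)=\min_{Q\in\Omega}Q(u)$. These are forms, because $\Omega$ is compact. Since $T\Omega=\Omega$ and $T$ preserves the order, we have $\overline E\leq T\overline E$ and $T\underline E\leq\underline E$. By the claim, $\overline E(u_j)=\underline E(u_j)$ for all $j$. Now~\eqref{e-compare} gives $\overline E\leq\underline E$, so $\Omega$ is a single point.
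\end{proof}

\section{Uniqueness of self-similar energies}\label{sec-unique}
We first determine $d$ in the situations described in the introduction.

\begin{proof}[Proof of Theorem~\ref{th-unique}]
We have already noted that $\ell=1$. Every $q\in V_0$ is periodic and $\mathcal U_q$ has a single element $U$. We write $h_q=h_U$. The sets $I_j=\set{q\in V_0}{h_q\in Z_j}$ are pairwise disjoint. If $u\in Z_j$ and $\partial_qG(u)\neq0$, then $\Pi_qu$ is a non-zero multiple of $h_q$ lying in $Z_j$. Thus
\begin{equation}\label{e-Ij}
u\in Z_j\ \text{ and }\ \partial_qG(u)\neq0\implies q\in I_j\enspace.
\end{equation}
The partial derivatives of $G$ at $u_j$ sum to zero and do not all vanish, so $\#I_j\geq2$. This proves that $d\leq\#V_0/2$, and (i) follows.

Let $\Grp$ be a symmetry group, and take $G$ invariant. Uniqueness of minimizers gives $A_i(u\circ g)=(A_{g\cdot i}u)\circ g_i$. We claim that
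\begin{equation}\label{e-equiv}
h_{g(q)}\circ g\ \text{ is a positive multiple of }\ h_q\qquad(g\in\Grp,\ q\in V_0)\enspace.
\end{equation}
Fix $q,q'\in V_0$, and let $i,i'$ be the letters such that $F_i(q)=q$ and $F_{i'}(q')=q'$. If $g(q)=q'$, then~\eqref{e-sym} and the uniqueness of the address of $q'$ give $g\cdot i=i'$ and $g_i(q)=q'$. The injective map $g\mapsto g_i=F_{i'}^{-1}\circ g\circ F_i$ therefore permutes the finite set $\set{g\in\Grp}{g(q)=q'}$. Moreover, $B_q(h_{q'}\circ g)=h_{q'}\circ g_i$. So $h_{q'}\circ g$ is a periodic point of $B_q$. It is then equal to its image by $\Pi_q$, which proves~\eqref{e-equiv}.

Suppose that $\Grp$ is transitive and that $E_c$ is invariant. By~\eqref{e-equiv}, the ratio $E_c(h_q)/G(h_q)$ does not depend on $q$. It equals $c_j$ for $q\in I_j$. Hence all the $c_j$ coincide, and $E_c$ is a multiple of $G$. This proves (ii).

For (iii), draw an arc from $q$ to $q'\neq q$ when $\partial_{q'}G(h_q)\neq0$. This digraph is $\Grp$-invariant by~\eqref{e-equiv}. Every vertex has an outgoing arc, so some strongly connected component has at least two elements. These components form an invariant partition, so by primitivity the digraph is strongly connected. By~\eqref{e-Ij}, no arc leaves $I_1$. Hence $I_1=V_0$ and $d=1$.
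\end{proof}

\begin{remark}\label{r-nested}
Suppose that each point of $V_0$ is fixed by some $F_i$, and that a symmetry group is transitive on $V_0$. This holds for nested and affine nested fractals with symmetric weights, where $V_0$ is the set of essential fixed points; see~\cite{Lin90,FHK94} and~\cite[\S3.8]{Kig01}. Then $K$ is simple. Indeed, if $q$ is a leaf of a spanning tree of $(V_0,\sim)$, then $V_0\setminus\{q\}$ lies in one component of $K\setminus\{q\}$. By transitivity, the same is true of every $q$.
\end{remark}

\begin{remark}\label{r-vicsek}
Consider the Vicsek set with unit weights, where $V_0$ consists of the four corners of a square. Let $Q_c(u)=\min_{t\in\R}\sum_{x\in V_0}c_x|u(x)-t|^p$, where $c_x=c_1$ on one diagonal and $c_x=c_2$ on the other. The series law gives $TQ_c=3^{1-p}Q_c$; for $p=2$, see~\cite{Met93}. Hence $d=2=\#V_0/2$. The lines spanned by $(1,0,-1,0)$ and $(0,1,0,-1)$ are the minimal stable sets, and $Q_c$ takes the values $2c_1$ and $2c_2$ at these vectors. So there are no other eigenforms. If every $F_i$ is preceded by a quarter turn of the square, $T$ also exchanges $c_1$ and $c_2$. The integer $\ell$ therefore cannot be dropped from Theorem~\ref{th-main}(iii).
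\end{remark}

We return to general p.c.f.\ sets. Given an equivalence relation $J$ on $V_0$, let $X_J\subset X$ be the space of functions that are constant on its classes. Let $W_J$ be the set of $v\in\R^{V_1}$ such that $v\circ F_i\in X_J$ for all $i$. The relation is \emph{non-trivial} if $\{0\}\neq X_J\neq X$, and it is \emph{preserved} if $X_J=\set{v|_{V_0}}{v\in W_J}$. For a preserved $J$, let $T_J$ be defined on functions on $X_J$ by~\eqref{e-T}, with the additional constraint $v\in W_J$. Following Sabot~\cite{Sab97}, we introduce the Collatz-Wielandt numbers
\[
\overline r_J=\inf\set{r>0}{\exists E,\ TE\leq rE}\enspace,\qquad
\underline r_J=\sup\set{r>0}{\exists E',\ T_JE'\geq rE'}\enspace.
\]
Here $E$ ranges over the elements of $C$ that are invariant under translations by $X_J$ and vanish only on $X_J$, and $E'$ ranges over the restrictions of forms to $X_J$. The existence part of Sabot's theory was extended to all $p$ in~\cite{CGQ22}. The next result extends its uniqueness part.

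\begin{proposition}\label{p-sabot}
If $\overline r_J<\underline r_J$ for every non-trivial preserved relation $J$, then $T$ has at most one eigenform up to a factor.
\end{proposition}
\begin{proof}
The hypothesis is unchanged when the weights are rescaled. So assume that an eigenform exists, that its eigenvalue is $1$, and that $d\geq2$. As $\epsilon\downarrow0$, the eigenforms $E_{(1,\epsilon,\dots,\epsilon)}$ decrease to a Markovian function $Q$ such that $Q^{1/p}$ is a seminorm. Since infima commute, $TQ=Q$. We have $Q=G$ on $Z_1$ and $Q=0$ on $Z_2$.

The null space of $Q$ contains the constants and is preserved by composition with Lipschitz functions. Let $J$ relate two points when every element of this space takes the same value at both. A generic element separates the classes of $J$, so the null space is $X_J$. The relation $J$ is non-trivial. It is preserved, because $TQ=Q$ and a seminorm attains its infimum on a finite dimensional affine space.

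Let $TE\leq rE$, with $E$ as in the definition of $\overline r_J$. Then $aQ\leq E$ for some $a>0$, and so $aQ\leq r^nE$ for all $n$. Hence $\overline r_J\geq1$. Next, let $T_JE'\geq rE'$, and let $u$ achieve the maximum $\beta$ of $E'/G$ on $Z_2\setminus\{0\}$. Since $Z_2\subset X_J$ is stable, $(Hu)|_{V_1}\in W_J$. Therefore
\[
rE'(u)\leq\sum_i\rho_iE'(A_iu)\leq\beta G(u)=E'(u)\enspace.
\]
Thus $\underline r_J\leq1\leq\overline r_J$, contrary to the hypothesis.
\end{proof}

It remains to pass from forms on $V_0$ to energies on $K$. Let $\mathscr C(K)$ be the space of continuous real functions on $K$, with the uniform norm. By a \emph{self-similar $p$-energy} we mean a lower semicontinuous map $\En:\mathscr C(K)\to[0,\infty]$ with the following properties:
\begin{enumerate}
\item[(a)] $\En(f)=\sum_i\rho_i\En(f\circ F_i)$ for all $f$;
\item[(b)] $\En((f\vee a)\wedge b)\leq\En(f)$ for all real $a\leq b$;
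\item[(c)] the \emph{trace} $u\mapsto\inf\set{\En(f)}{f|_{V_0}=u}$ is a form.
\end{enumerate}
If $TE=E$, then $\Lambda_nE(f|_{V_n})$ is nondecreasing in $n$ by~\eqref{e-trace}. We denote its limit by $\Lambda_\infty E(f)$.

\begin{proposition}\label{p-continuum}
The trace $E$ of a self-similar $p$-energy $\En$ satisfies $TE=E$, and $\En=\Lambda_\infty E$. Moreover, suppose that $T$ has a fixed form and that $\ell=1$. If $Q$ is a convex Markovian form and $Q_\infty=\lim_nT^nQ$, then $\Lambda_nQ$ $\Gamma$-converges on $\mathscr C(K)$ to $\Lambda_\infty Q_\infty$.
\end{proposition}
\begin{proof}
By (K2), continuous functions on the $n$-cells can be glued as soon as they agree at the vertices. So (a) implies that $\Lambda_nE$ is the trace of $\En$ on $V_n$. Hence $TE=E$ and $\Lambda_\infty E\leq\En$. Given $f$, choose $f_n$ equal to $f$ on $V_n$, with $\En(f_n)\leq\Lambda_nE(f)+1/n$. By (a) and (b), we can truncate $f_n$ on each $n$-cell so that it stays between the extreme values of $f$ at the vertices of that cell. Then $f_n\to f$ uniformly, and lower semicontinuity gives $\En(f)\leq\Lambda_\infty E(f)$.

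For the second assertion, let $f_n\to f$ uniformly. For fixed $m$, \eqref{e-trace} gives
\[
\Lambda_nQ(f_n)\geq\Lambda_m(T^{n-m}Q)(f_n)\longrightarrow\Lambda_mQ_\infty(f)\enspace,
\]
so that $\liminf_n\Lambda_nQ(f_n)\geq\Lambda_\infty Q_\infty(f)$. Conversely, given $f$, take $m=\lfloor n/2\rfloor$, and let $v_n$ minimize $\Lambda_nQ$ among the extensions of $f|_{V_m}$. Since $Q$ is Markovian, we can truncate $v_n$ on each $m$-cell as above. Then $\max_{V_n}|v_n-f|\to0$. By Tietze's theorem, the $v_n$ have continuous extensions $f_n$ that converge uniformly to $f$. Finally,
\[
\Lambda_nQ(f_n)=\Lambda_m(T^{n-m}Q)(f)\leq M(T^{n-m}Q/Q_\infty)\,\Lambda_\infty Q_\infty(f)\enspace,
\]
and the first factor on the right tends to $1$ by Theorem~\ref{th-conv}.
\end{proof}

\begin{corollary}
On the Sierpi\'nski gasket, for every $1<p<\infty$, any two self-similar $p$-energies with proportional weights are proportional.
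\end{corollary}
\begin{proof}
Their traces are eigenforms of the same map $T$. They have the same eigenvalue, so the two families of weights coincide. The traces are proportional by Theorem~\ref{th-unique}(i), and they determine the energies by Proposition~\ref{p-continuum}.
\end{proof}

\end{document}
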